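\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\G}{\mathbb G}
\newcommand{\ft}{\mathfrak t}\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\sH}{\mathsf H}\newcommand{\sK}{\mathsf K}\newcommand{\sA}{\mathsf A}
\newcommand{\ii}{\mathbf i}\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Cyc}{Cyc}\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
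\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}
\title{The integral mirror conjecture for flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every flag variety, the mirror isomorphism identifies equivariant
$K$-theory with the integral rapid decay homology of the Berenstein--Kazhdan geometric
crystal, and the Euler form with the Seifert form. This refines the $D$-module mirror
theorems of Lam--Templier and Chow in the way conjectured by Iritani and by
Katzarkov--Kontsevich--Pantev. The geometric input is that the superpotential has no
critical points at infinity. The same input shows that the exponential sums of a geometric
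crystal are pure, over every finite field. As a corollary we obtain Gamma conjecture~II in
the Grothendieck group for flag varieties with semisimple small quantum cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a simple algebraic group of adjoint type and $P\subsetneq G$ a standard parabolic
subgroup. Write $Y=G^\vee/P^\vee$ for the flag variety of the Langlands dual group. The main
theorem of Lam--Templier \cite{LT} identifies the equivariant quantum $D$-module of $Y$ with
the character $D$-module of the geometric crystal of $(G,P)$, provided that $P^\vee$ is
minuscule. Chow \cite{Ch1} has since proved this for all $P$.

Both theorems are statements over $\C$. Each of the two $D$-modules also has a lattice of
solutions, coming from vector bundles on one side and from integration cycles on the other.
We prove, for all $P$, that these lattices and their bilinear forms agree. This is the top
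row of Figure~\ref{fig:square}.

\begin{figure}[h]
\[
\begin{array}{ccc}
\text{$A$-model}&&\text{$B$-model}\\[4pt]
\boxed{\text{equivariant $K$-group of $Y$}}&\xrightarrow{\ \text{Theorem \ref{intro:main}}\ }&
\boxed{\text{cycles on the geometric crystal}}\\[6pt]
\big\downarrow\,{\scriptstyle\text{Gamma class}}&&\big\downarrow\,{\scriptstyle\text{periods}}\\[6pt]
\boxed{\text{solutions of quantum $D$-module}}&\xrightarrow{\ \text{\cite{LT,Ch1}}\ }&
\boxed{\text{solutions of character $D$-module}}
\end{array}
\]
\caption{Two lattices of solutions.}\label{fig:square}
\end{figure}

\subsection{Cycles on a geometric crystal}\label{intro:crystal}
In the notation of \S\ref{s:roots}, the geometric crystal of Berenstein--Kazhdan \cite{BK} is
the variety $X=UZ(L_P)\dot w_PU\cap B_-$ with the three maps
\[
f(u_1t\dot w_Pu_2)=\psi(u_1)+\psi(u_2),\qquad \pi(u_1t\dot w_Pu_2)=t,\qquad
\gamma:X\to B_-/U_-=T .
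\]
The fibers $X_t=\pi^{-1}(t)$ are smooth and affine of dimension $d=\dim Y$. With the function
$f$ they form Rietsch's Landau--Ginzburg model \cite{Ri}.

Let $\Lambda$ be the cocharacter lattice of $T$. Its group ring $\sA=\Z[\Lambda]$ is the
representation ring of $T^\vee$. The covering
$\widetilde X=\{(x,v)\in X\times\ft\mid \exp v=\gamma(x)\}$ has deck group $\Lambda$, acting
by $v\mapsto v+2\pi\ii\lambda$, and carries the functions $\gamma^h=e^{\ip{h,v}}$ for
$h\in\ft^*$. The lattice of the $B$-model is the $\sA$-module
\[
\sH_t:=H_d\bigl(\widetilde X_t,f^{-1}(y);\Z\bigr),\qquad y\gg0 .
\]
We show that these modules form a local system on $Z(L_P)$. Intersecting one cycle with the
half-turn of another defines the \emph{Seifert form} $[\cdot,\cdot)$ on $\sH_t$. For positive
$t$, the totally positive part of $X_t$ gives a class $C_+\in\sH_t$.

\subsection{The Gamma-integral structure}
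The lattice of the $A$-model is $\sK:=K_{T^\vee}(Y)$ with its Euler form $\chi$. Using the
Gamma class of $Y$, one attaches to each $E\in\sK$ a solution $s(E)$ of the quantum
differential equation; see \eqref{eq:s}. Iritani \cite{Ir} and Katzarkov--Kontsevich--Pantev
\cite{KKP} conjectured that these solutions are exactly the periods of the integral cycles of
the mirror. Iritani proved this in the toric case.

For flag varieties the best previous result is due to Chow \cite{Ch2}, who shows that
$s(\cO_Y)$ is the period of $C_+$. Monodromy then accounts for the line bundles. In general
these span a sublattice of smaller rank in $K(Y)$, as happens already for the Grassmannian
$\mathrm{Gr}(2,4)$. It remains to find a cycle for every vector bundle, and to show that all
cycles are accounted for.

\subsection{The integral mirror isomorphism}
Let $\eta_\sigma$ be the de Rham class that corresponds to $\sigma\in H^*_{T^\vee}(Y)$ under
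the $D$-module isomorphism, and let $(\cdot,\cdot)$ be the Poincar\'e pairing.

\begin{theorem}[Theorem \ref{t:main}]\label{intro:main}
Let $P$ be arbitrary, and fix $t\in Z(L_P)$ together with a logarithm. There is a unique
isomorphism of $\sA$-modules $\Cyc:K_{T^\vee}(Y)\to\sH_t$ such that
\[
(s(E),\sigma)=\int_{\Cyc(E)}e^{-f/\hbar}\gamma^{h/\hbar}\eta_\sigma
\]
for all $E$ and $\sigma$. It carries the Euler form to the Seifert form.
\end{theorem}

Forgetting the torus gives $K(Y)\cong H_d(X_t,f^{-1}(y);\Z)$. To our knowledge the theorem is
new even in the minuscule setting of \cite{LT}.

\subsection{Application: Stokes data}
The lattice $\sH_t$ is a direct sum over the critical points of $f$. We transport this
decomposition to $K(Y)$ in Corollary~\ref{c:stokes}. In the semisimple case the result is as
follows.

\begin{corollary}[Corollary \ref{c:stokes}]\label{intro:stokes}
Suppose that the small quantum cohomology of $Y$ is semisimple at $t$, with idempotents $e_i$
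and eigenvalues $c_1(Y)\star e_i=u_ie_i$. Assume that distinct eigenvalues have distinct
imaginary parts, and that $\im u_1\ge\im u_2\ge\cdots$. Then $K(Y)$ has a basis $(E_i)$ with
$\chi(E_i,E_i)=1$ and $\chi(E_i,E_j)=0$ for $i>j$, such that
$\hbar^{-d/2}e^{u_i/\hbar}s(E_i)|_{h=0}$ tends to a nonzero multiple of $e_i$ as $\hbar\to0$
in a sector $|\arg\hbar|<\pi/2+\varepsilon$.
\end{corollary}

The condition on imaginary parts is the choice of an admissible phase, and can be arranged by
rotating $t$. The corollary is Gamma conjecture~II of Galkin--Golyshev--Iritani \cite{GGI} at
the level of the Grothendieck group. It applies to all minuscule and cominuscule varieties and
to all complete flag varieties; see \cite[\S1]{LLYZ} for the known semisimple cases. The full
conjecture also asks that the $E_i$ be the classes of a full exceptional collection, and we do
not prove this. It is known for Grassmannians \cite{GGI} and quadrics \cite{HK}; see also
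\cite{HKLS}.

\subsection{Exponential sums}
For minuscule $P^\vee$, the comparison of \cite{LT} with the Kloosterman sheaves of
Heinloth--Ng\^o--Yun \cite{HNY} shows that the exponential sums of $X$ are pure. This is
called the Ramanujan property in \cite{LT}. We establish it for all $P$, with no restriction
on the characteristic.

\begin{theorem}[Theorem \ref{t:pure}]\label{intro:pure}
Let $G$ be split over a finite field $k$. Let $\mathbf e$ be a nontrivial character of $k$ and
$\vartheta$ any character of $T(k)$. Up to the sign $(-1)^d$, the sums below are the Frobenius
traces of a lisse sheaf on $Z(L_P)$ of rank $|W^P|$, pure of weight $d$. In particular, for
every $t\in Z(L_P)(k)$,
\[
\Bigl|\sum_{x\in X_t(k)}\vartheta(\gamma(x))\,\mathbf e(f(x))\Bigr|\le|W^P|\,|k|^{d/2}.
\]
\end{theorem}

\subsection{The method}
The variety $X_t$ is open in the unipotent radical $N$ of $P$. In \S\ref{s:critical} we
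construct a correspondence on $N$ along which $f$ changes by a function that is regular even
where $f$ has poles. The derivative of this function vanishes neither on the boundary of
$X_t$ in $N$ nor, after rescaling, at infinity in $N$. Over $\C$ this gives a Palais--Smale
condition, and it follows that $\sH_t$ is free and unimodular. In characteristic $p$ it forces
the boundary cohomology to vanish.

The two lattices are then compared over the whole torus $T^\vee$. At its generic point, the
powers of the canonical bundle span $\sK$, so Chow's identity determines a matrix of rational
functions. We show that this matrix and its inverse have no poles, and then that they have
integer coefficients. Theorem~\ref{intro:main} relies on the preprints \cite{Ch1,Ch2} through
Theorem~\ref{t:chow} below. Theorem~\ref{intro:pure} is independent of them.

\subsection{Other related works}
Several ideas in the proofs are borrowed. Deducing the equality of two lattices from their
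unimodularity is Iritani's argument in the toric case \cite{Ir}. Generation by divisors after
equivariant localization is used in \cite{LT} for the Peterson isomorphism. The equations of
the critical locus in \S\ref{s:critical} are a form of those of Peterson and Rietsch
\cite{Ri}. The topology in \S\ref{s:thimbles} follows Broughton's treatment of tame
polynomials \cite{Br}. Killing stalks by equivariance against an additive character is the
cleanness argument of \cite{BBM,HNY}. We apply it to a deformation of our correspondence
modelled on the tangent groupoid \cite[II.5]{Co}.

The $D$-module theorem has been extended in a different direction, to big quantum cohomology,
in \cite{HLYZZ}, with applications in \cite{LLYZ}. Cass--Gu--Zelingher \cite{CGZ} relate
geometric crystals over finite fields to Kloosterman sheaves and to Bessel functions of
generic principal series.

\section{Preliminaries}
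\subsection{Root systems and the grading}\label{s:roots}
The group $G$ is split over a field $k$, and $k=\C$ except in \S\ref{s:critical} and
\S\ref{s:finite}. Fix a pinning, with torus $T$, opposite Borel subgroups $B=TU$ and
$B_-=TU_-$, and root subgroups $x_i,y_i$ for the simple roots $\alpha_i$, $i\in I$. Let
$R\supset R^+$ be the roots and the positive roots. We lift $w\in W$ to $\dot w$ by using
$\dot s_i=x_i(-1)y_i(1)x_i(-1)$ along a reduced word. The homomorphism $\psi:U\to\G_a$ is
given by $\psi(x_i(a))=a$. Let $F\in\fg^*$ be equal to $d\psi$ on $\fu$ and to zero on
$\fb_-$.

Let $P$ correspond to $I_P\subsetneq I$, and put $J=I\setminus I_P$. Write $L_P$ for the Levi
subgroup, $U_L=U\cap L_P$, and $N,N_-$ for the unipotent radicals of $P$ and of its opposite
$P_-$. Let $R_N\subset R^+$ be the set of roots of $N$, so that $|R_N|=d$. Let $W^P$ be the
set of minimal representatives of $W/W_P$. Put $w_P=w_0^Pw_0$, the product of the longest
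elements of $W_P$ and $W$. The coordinates $q_j=\alpha_j(t)$, $j\in J$, identify $Z(L_P)$
with $\G_m^J\subset\A^J$, and we use $t$ and $q$ for the same point.

Put $\nu=\sum_{\alpha\in R_N}\alpha^\vee=\rho^\vee-w_P\rho^\vee$. The integer
$\ip{\alpha_i,\nu}$ is zero for $i\in I_P$ and positive for $i\in J$, so the stabilizer of
$\nu$ in $W$ is $W_P$. Let $\zeta\in\G_m$ act on $X$ and on $N$ through conjugation by
$\rho^\vee(\zeta)$, and on $\A^J$ by $q_j\mapsto\zeta^{\ip{\alpha_j,\nu}}q_j$. Conjugating
$u_1t\dot w_Pu_2$ gives, as in \cite[\S6]{LT},
\begin{equation}\label{eq:homog}
f(\zeta\cdot x)=\zeta f(x),\qquad\pi(\zeta\cdot x)=\zeta\cdot\pi(x),\qquad
\gamma(\zeta\cdot x)=\gamma(x).
\end{equation}
An ordering of the root subgroups gives coordinates $z_\alpha$ on $N$, of degree $\hgt\alpha$.
We also fix root vectors $\xi_\alpha\in\fg_{-\alpha}$, $\alpha\in R_N$. They form a basis of
$\fn_-$.

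\subsection{Solutions of the quantum connection}\label{s:quantum}
We identify $H^*_{T^\vee}(\mathrm{pt})$ with $\Sym\ft=\C[\ft^*]$ by
$c_1(\C_\lambda)=\lambda$, and write $h$ for a point of $\ft^*$. For $j\in J$ let
$L_j=G^\vee\times^{P^\vee}\C_{-\varpi_j^\vee}$. The quantum differential equation is
\begin{equation}\label{eq:qde}
\hbar q_j\partial_{q_j}s+c_1(L_j)\star s=0\qquad(j\in J).
\end{equation}
Givental's fundamental solution is
$S=\bigl(\sum_\beta q^\beta S_\beta\bigr)\circ\prod_jq_j^{-c_1(L_j)/\hbar}$. Here $S_0=1$, and
for $\beta\ne0$
\[
(S_\beta\sigma',\sigma)=-\Bigl\langle\frac{\sigma'}{\hbar+\mathfrak c},\sigma\Bigr\rangle_{0,2,\beta},
\]
with $\mathfrak c$ the cotangent class at the first marked point. Let $\delta_1,\dots,\delta_d$
be the equivariant Chern roots of the tangent bundle. For $\hbar>0$ and an equivariant bundle
$E$ with Chern roots $\epsilon_i$, put
\begin{equation}\label{eq:s}
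s(E):=S\Bigl(\hbar^d\prod_{i=1}^d\hbar^{\delta_i/\hbar}\,\Gamma(1+\delta_i/\hbar)\cdot
\mathrm{Ch}(E)\Bigr),\qquad \mathrm{Ch}(E)=\sum_ie^{2\pi\ii\epsilon_i/\hbar}.
\end{equation}
This is holomorphic in $\log q$, and in $h$ near $0$ (see \cite[\S3]{Ch2}, or
Lemma~\ref{l:frame}). The map $s$ is $\sA$-linear when $e^\lambda$ acts by
$e^{2\pi\ii\ip{h,\lambda}/\hbar}$. Continuation around $q_j=0$ turns $s(E)$ into
$s(E\otimes L_j^{-1})$. Hence continuation along the loop $\nu(e^{\ii\theta})t$ turns it into
$s(E\otimes\omega_Y)$, where $\omega_Y$ is the canonical bundle.

The structure sheaves of the Schubert varieties form an $\sA$-basis of $\sK$. Restriction to
the fixed points $w\in W^P$ is injective, and $\omega_Y|_w=e^{w\nu}$. The Euler form
$\chi(E,E')=\chi_{T^\vee}(E^\vee\otimes E')$ is unimodular over $\sA$; see \cite{KK}. It is
antilinear in $E$ for the involution $\overline{e^\lambda}=e^{-\lambda}$, and Serre duality
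reads
\begin{equation}\label{eq:serre}
\chi(E,E')=(-1)^d\,\overline{\chi(E',E\otimes\omega_Y)}.
\end{equation}

\subsection{Chow's theorems}
Let $\mathrm{GM}$ be the cokernel of
\[
\hbar d-df\wedge{}+\ip{h,\gamma^{-1}d\gamma}\wedge{}:\
\Omega^{d-1}(X/Z(L_P))\otimes\Sym(\ft)[\hbar]\longrightarrow
\Omega^{d}(X/Z(L_P))\otimes\Sym(\ft)[\hbar].
\]
It carries the Gauss--Manin connection of the integrand $e^{-f/\hbar}\gamma^{h/\hbar}$. Our
$\hbar$ is the negative of that of \cite{Ch1}. Let $\omega$ be the fiberwise volume form of
$X$. For positive $t$, Lusztig's coordinates identify the totally positive part
$C_+\subset X_t$ with $\R^d_{>0}$, and $\omega$ with $\prod da_i/a_i$. We orient $C_+$ by
$\omega$, and lift it to $\widetilde X_t$ by the real logarithm of $\gamma$.

\begin{theorem}[Chow]\label{t:chow}\
\begin{enumerate}
\item There is a $\Sym(\ft)[\hbar,q^{\pm1}]$-linear isomorphism
$H^*_{T^\vee}(Y)[\hbar,q^{\pm1}]\to\mathrm{GM}$, $\sigma\mapsto\eta_\sigma$, with
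$\eta_1=\omega$. It takes $\hbar q_j\partial_{q_j}-c_1(L_j)\star$ to the Gauss--Manin action
of $\hbar q_j\partial_{q_j}$.
\item At $\hbar=0$ and $h=0$, the map $\sigma\mapsto\eta_\sigma/\omega$ is a ring isomorphism
from quantum cohomology to the Jacobian ring of $f$, and it sends $c_1(Y)$ to $f$.
\item For $\hbar>0$, positive $t$, and $h$ near $0$, we have
$(s(\cO_Y),\sigma)=\int_{C_+}e^{-f/\hbar}\gamma^{h/\hbar}\eta_\sigma$.
\end{enumerate}
\end{theorem}

Assertion (1) and the ring isomorphism are \cite[Thm.~1.2]{Ch1}. The statement on $c_1(Y)$ is
the first Chern class theorem of \cite{Ch2}, and (3) is \cite[Thm.~1.9]{Ch2}.

\section{Critical points of the superpotential}\label{s:critical}
In this section the field $k$ is arbitrary, and points are geometric points.

\subsection{Coordinates on the geometric crystal}
Let $U'=\dot w_PU\dot w_P^{-1}=U_LN_-$. For $t\in Z(L_P)$ define a character of $U'$ by
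$\psi'_q(m)=\psi(\dot w_P^{-1}t^{-1}mt\dot w_P)$. The simple roots of $U'$ are the $\alpha_i$
with $i\in I_P$ and the $-w_0^P\alpha_j$ with $j\in J$. Recall that
$\dot wx_i(a)\dot w^{-1}=x_{i'}(a)$ whenever $w\alpha_i=\alpha_{i'}$. Therefore
\begin{equation}\label{eq:psi}
\psi'_q=\psi'_0+\sum_{j\in J}q_j\psi^{(j)},
\end{equation}
where $\psi'_0$ agrees with $\psi$ on $U_L$ and is trivial on $N_-$, and each $\psi^{(j)}$ is
trivial on $U_L$. This formula defines $\psi'_q$ for all $q\in\A^J$.

Let $N^\circ=\{u\in N\mid u\dot w_P\in B_-U\}$. It is the set of $u$ for which $B_-u$ lies in
the open $U'$-orbit of $B_-\backslash G$. For $u\in N^\circ$ there is a unique $v(u)\in U'$
with $uv(u)\dot w_P\in B_-$. Let $\gamma_0(u)\in T$ be the torus part of this element. The
map $(u,t)\mapsto uv(u)t\dot w_P$ is an isomorphism $N^\circ\times Z(L_P)\cong X$, under which
\begin{equation}\label{eq:f}
f=f_q(u):=\psi(u)+\psi'_q(v(u)),\qquad\gamma=\gamma_0(u)\,w_P^{-1}(t).
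\end{equation}
The product $uv(u)\dot w_P$ can be formed in the simply connected cover of $G$, so $\gamma_0$
lifts to the torus $T_{\rm sc}$ of that cover. The fundamental characters of the lift are the
principal minors of $u\dot w_P$. They are regular on $N$, and $N^\circ$ is the locus where
none of them vanishes. Consequently
\begin{equation}\label{eq:proper}
(u,\gamma_0):N^\circ\to N\times T\quad\text{is a finite morphism.}
\end{equation}

\subsection{A correspondence}\label{s:corr}
Define
\[
\cZ:=\{(u,m,u')\in N\times U'\times N\mid b:=u'mu^{-1}\in B_-\},
\]
and let $\bar b\in T$ be the torus part of $b$. Write $m=ln$ with $l\in U_L$ and $n\in N_-$.
The defining condition becomes $nu^{-1}=(u'l)^{-1}b$. Thus $(u,m,u')\mapsto(u,n)$ identifies
$\cZ$ with the open subset $\{nu^{-1}\in UB_-\}$ of $N\times N_-$. This subset contains
$N\times\{1\}$, where $m=1$ and $u'=u$. In particular $u:\cZ\to N$ is smooth. So is $u'$, by
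the symmetry $(u,m,u')\mapsto(u',m^{-1},u)$.

Differentiating $u'$ at $n=1$ in the direction $\xi\in\fn_-$ gives a vector field $V_\xi$ on
$N$. We introduce a regular function $\varphi_q$ on $\cZ$ and a polynomial map
$\kappa:N\times\A^J\to\fn_-^*$:
\[
\varphi_q:=\psi(u')-\psi(u)+\psi'_q(m),\qquad
\kappa(u,q)(\xi):=d\psi'_q(\xi)-F(\Ad_u\xi).
\]

\begin{lemma}\label{l:corr}\
\begin{enumerate}
\item On $\cZ$ we have $u\in N^\circ$ if and only if $u'\in N^\circ$. In that case
\[
v(u')=mv(u),\qquad f_q(u')=f_q(u)+\varphi_q,\qquad\gamma_0(u')=\bar b\,\gamma_0(u).
\]
\item At $n=1$, the derivative of $\varphi_q$ in the direction $\xi$ is $\kappa(u,q)(\xi)$,
and that of $\bar b$ is the $\ft$-component of $\Ad_u\xi$.
\item The fields $V_{\xi_\alpha}$, $\alpha\in R_N$, form a frame on $N^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cosets $B_-u=B_-u'm$ and $B_-u'$ lie in one $U'$-orbit, and
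$u'mv(u)\dot w_P=b\,uv(u)\dot w_P$. This gives (1).

Since $\psi'_q=\psi$ on $U_L$, we have $\varphi_q=\psi(u'lu^{-1})+\psi'_q(n)$. Now
differentiate the factorization $unu^{-1}=(u'lu^{-1})^{-1}b$. The derivative of $u'lu^{-1}$ is
minus the $\fu$-component of $\Ad_u\xi$, and that of $b$ is its $\fb_-$-component. This gives
(2).

By (1), the map $(u,u')$ is an isomorphism from the part of $\cZ$ over $N^\circ$ onto
$N^\circ\times N^\circ$, with inverse given by $m=v(u')v(u)^{-1}$. This gives (3).
\end{proof}

\begin{proposition}\label{p:kappa}\
\begin{enumerate}
\item If $u\in N$ and $u\ne1$, then $\kappa(u,0)\ne0$.
\item Let $q\in\G_m^J$ and $u\in N\setminus N^\circ$. There is a homomorphism $m:\G_a\to U'$
with $um(z)u^{-1}\in U_-$ and $\psi'_q(m(z))=z$. Moreover $\kappa(u,q)\ne0$.
\item For $q\in\G_m^J$, the critical scheme of $f_q$ on $N^\circ$ is finite of length $|W^P|$.
\end{enumerate}
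\end{proposition}

\begin{proof}
(1) Write $u=u_-\dot wp$ with $u_-\in U_-$, $w\in W^P$ and $p\in P_-$. As $N\cap P_-=1$, we
have $w\ne1$. Choose $i$ with $w^{-1}\alpha_i<0$. Since $w$ keeps the negative roots of $L_P$
negative, $w^{-1}\alpha_i$ is a root of $N_-$. So $\Ad_u\fn_-=\Ad_{u_-\dot w}\fn_-$ contains
$\Ad_{u_-}e$, where $e=dx_i(1)$. This vector lies in $e+\fb_-$, and $F$ takes the value $1$ on
it. Since $d\psi'_0$ vanishes on $\fn_-$, the claim follows.

(2) Write $u=b\dot wm_0$ with $b\in B_-$, $w\in W$ and $m_0\in U'$. The orbit of $B_-u$ is not
open, so $w\beta<0$ for some simple root $\beta$ of $U'$. The character $\psi'_q$ restricts to
an isomorphism on the root subgroup $U_\beta$. Hence a parametrization of $m_0^{-1}U_\beta m_0$
has the required properties.

Consider the linear form $d\psi'_q-F\circ\Ad_u$ on $\fu'=\fu_L\oplus\fn_-$. It vanishes on
$\fu_L$, because $\psi$ is invariant under conjugation by $U$. It takes the value $1$ on
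$dm(1)$. Therefore its restriction $\kappa(u,q)$ to $\fn_-$ is nonzero.

(3) By Lemma~\ref{l:corr} we have $V_\xi f_q=\kappa(\cdot,q)(\xi)$. Together with (2), this
shows that the critical scheme is the fiber over $d\psi'_q|_{\fn_-}$ of the map
$N\to\fn_-^*$ with components $F(\Ad_u\xi_\alpha)$. These components are homogeneous of
degree $\hgt\alpha+1$, and by (1) their only common zero is $u=1$. So the map is finite and
flat, of degree $\prod_{\alpha\in R_N}(\hgt\alpha+1)/\hgt\alpha$. The same product over $R^+$
equals $|W|$ by \cite{Ma}. Applying this to $G$ and to $L_P$ gives $|W|/|W_P|$.
\end{proof}

\section{Lefschetz thimbles}\label{s:thimbles}
We return to $k=\C$, and identify each $X_t$ with $N^\circ$.

\begin{proposition}\label{p:PS}
There is a complete Hermitian metric on $N^\circ$ with the following properties. Each
$\partial f_q/\partial q_j$ is Lipschitz. For every compact $Q\subset Z(L_P)$ there is $c>0$
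such that, outside a compact subset of $N^\circ$, we have $|df_q|\ge c$ for all $q\in Q$.
\end{proposition}

\begin{proof}
Let $e$ be a common multiple of the heights, and put
$r=\bigl(1+\sum_\alpha|z_\alpha|^{2e/\hgt\alpha}\bigr)^{1/2e}$. A homogeneous polynomial of
degree $i$ on $N$ is $O(r^i)$. Write $V_\alpha=V_{\xi_\alpha}$, and declare the frame
$r^{-\hgt\alpha}V_\alpha$ to be orthonormal.

The correspondence $\cZ$ is stable under conjugation by $T$, so $V_\alpha z_\beta$ is
homogeneous of degree $\hgt\alpha+\hgt\beta$. It follows that $\log r$ is Lipschitz. By
Lemma~\ref{l:corr}, $V_\alpha\log\gamma_0$ is a homogeneous polynomial of degree $\hgt\alpha$,
so $\log|\gamma_0|$ is Lipschitz. These two functions together define a proper map, by
\eqref{eq:proper}. Hence the metric is complete. Next,
$\partial f_q/\partial q_j=\psi^{(j)}\circ v$ has the constant derivative
$d\psi^{(j)}(\xi_\alpha)$ along $V_\alpha$, so it is Lipschitz.

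Finally,
\[
|df_q|^2=\sum_{\alpha\in R_N}r^{-2\hgt\alpha}\,|\kappa(u,q)(\xi_\alpha)|^2 .
\]
The difference $\kappa(u,q)-\kappa(u,0)$ is bounded for $q\in Q$. By homogeneity and
Proposition~\ref{p:kappa}(1), the sum therefore exceeds a positive multiple of $r^2$ when $r$
is larger than some $r_0$. The sum extends continuously to $N\times Q$. By
Proposition~\ref{p:kappa}(2), it is positive on the compact set
$(\{r\le r_0\}\setminus N^\circ)\times Q$, hence bounded below near that set.
\end{proof}

For a critical point $x$ of $f_q$, let $\sH_x$ be the $d$-th homology of a Milnor ball at $x$
relative to the Milnor fiber. It is free abelian, of rank the Milnor number of $x$, and the
other relative homology groups vanish.

\begin{proposition}\label{p:thimbles}
The groups $H_i(\widetilde X_t,f^{-1}(y);\Z)$ form local systems on the set of $(t,y)$ for
which $|y|$ exceeds the moduli of the critical values. They vanish for $i\ne d$. A system of
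non-crossing paths from the critical values to $y$, together with lifts of the critical points
to $\widetilde X_t$, gives an isomorphism
\begin{equation}\label{eq:thimbles}
H_d(\widetilde X_t,f^{-1}(y);\Z)\cong\bigoplus_x\sA\otimes\sH_x .
\end{equation}
In particular $\sH_t$ is a free $\sA$-module of rank $|W^P|$.
\end{proposition}

\begin{proof}
Let $t$ vary in a compact polydisc. Away from the critical set, let $\Xi$ be the vertical
vector field of type $(1,0)$ and of least norm with $\Xi f=1$. By Proposition~\ref{p:PS} it is
bounded outside any neighborhood of the critical set. The fields
$\partial_{q_j}-(\partial f/\partial q_j)\,\Xi$ annihilate $f$, and outside such a
neighborhood they grow at most linearly in the distance. As the metric is complete, no
trajectory of these fields escapes to infinity in finite time.

It follows that $(\pi,f)$ is a locally trivial fibration over its regular values. Multiply
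$\Xi$ by a function of $f$ that is $0$ on a disc containing the critical values and $1$
outside a slightly larger disc. The resulting flows trivialize the family of pairs
$(X_t,f^{-1}(y))$ locally. Similarly, $f_q$ is a trivial fibration over a small disc around a
critical value once the Milnor balls are removed: one modifies $\Xi$ on a compact set to make
it tangent to the Milnor spheres.

All these isotopies lift to $\widetilde X$. Retract $\C$ onto the union of the small discs and
the paths, and apply excision, as in \cite{Br}. Since the covering is trivial over each ball,
this gives \eqref{eq:thimbles} and the vanishing. The rank is given by
Proposition~\ref{p:kappa}(3).
\end{proof}

\subsection{The Seifert form}
Take a large closed disc centered at $0$ with $y$ on its boundary. Its preimage is a
deformation retract of $\widetilde X_t$. So there is an intersection number $a'\cdot b$
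between classes relative to the fibers over two different boundary points. Let $\varrho$
denote transport along the clockwise half-circle from $y$ to $-y$, and put $M=\varrho^2$. For
$a,b\in\sH_t$ define
\[
[a,b):=(-1)^{d(d-1)/2}\sum_{\lambda\in\Lambda}(\varrho a\cdot e^{-\lambda}b)\,e^\lambda\in\sA .
\]
This form is antilinear in $a$ and linear in $b$.

\begin{proposition}\label{p:seifert}\
\begin{enumerate}
\item The form $[\cdot,\cdot)$ is unimodular over $\sA$, and
$[a,b)=(-1)^d\,\overline{[b,Ma)}$.
\item The operator $M$ is the monodromy of $\sH_t$ along the loop $\nu(e^{\ii\theta})t$,
$0\le\theta\le2\pi$.
\item For positive $t$, the chain $C_+\cap\{f\le y\}$ defines a class $C_+\in\sH_t$ with
$[C_+,C_+)=1$. The thimble of any nondegenerate critical point also has self-pairing $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a direction such that the parallel lines through distinct critical values are
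distinct. Apply \eqref{eq:thimbles} to the two systems of opposite half-lines. Chains over
opposite half-lines can be made to meet only inside the Milnor balls. So the intersection
pairing is the direct sum of the local pairings between opposite Milnor fibers. These are the
Seifert forms of isolated singularities, which are unimodular \cite[\S2]{AGV}. The identity
follows from
$\varrho a\cdot b=(-1)^d\,b\cdot\varrho a=(-1)^d\,\varrho b\cdot Ma$
and the invariance of intersection numbers under deck transformations.

(2) By \eqref{eq:homog}, the $\G_m$-action lifts to $\widetilde X$, acting trivially on the
factor $\ft$. So the loop $(\nu(e^{\ii\theta})t,e^{\ii\theta}y)$ has trivial monodromy. The
counterclockwise turn of $y$ is $M^{-1}$, and the claim follows.

(3) On $C_+=\R_{>0}^d$ the function $f$ is $a_1+\dots+a_d$ plus a Laurent polynomial with
positive coefficients \cite[\S6]{LT}. Its Hessian in the variables $\log a_i$ is positive
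definite. Since $e^{-f}\omega$ is integrable by Theorem~\ref{t:chow}(3), the convex sublevel
sets have finite volume, and so they are compact. Thus $C_+\cap\{f\le y\}$ is a disc
containing a single critical point, which is a nondegenerate minimum.

Take a gradient-like field on this disc that equals the Euler field in Morse coordinates near
the minimum. Push the disc slightly along $-\ii$ times this field. The boundary moves
clockwise, and $\im f<0$ on the new disc except at the minimum. Completing the half-turn along
the boundary circle creates no further intersection. So $\varrho C_+$ meets $C_+$ once, with
the sign of $(1-\ii\varepsilon)\R^d\cdot\R^d$ in $\C^d$, and it misses the other deck
translates. This sign is $(-1)^{d(d-1)/2}$. The same argument applies to any thimble.
\end{proof}

\section{Periods}\label{s:periods}
In this section we show that each lattice spans the space of solutions at every $h$, apart
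from some explicit hyperplanes in the $A$-model. Let $\cH$ be the holomorphic vector bundle on
$\ft^*$ given by the free module $H^*_{T^\vee}(Y)$.

\subsection{The $B$-model}
Let $a\in\sH_t$, and for $y\gg0$ represent it by a chain $a_y$ with boundary in $f^{-1}(y)$.
For $\hbar>0$ and an algebraic relative $d$-form $\eta$, put
\begin{equation}\label{eq:period}
\int_ae^{-f/\hbar}\gamma^{h/\hbar}\eta:=\lim_{y\to+\infty}\int_{a_y}e^{-f/\hbar}\gamma^{h/\hbar}\eta .
\end{equation}
Define $\Pi(a)$ by $(\Pi(a),\sigma)=\int_ae^{-f/\hbar}\gamma^{h/\hbar}\eta_\sigma$. The map
$\Pi$ is $\sA$-linear in the same sense as $s$.

\begin{proposition}\label{p:periods}
The limit \eqref{eq:period} exists, is entire in $h$, and depends only on the class of $\eta$
in $\mathrm{GM}$. If $a$ is transported with $t$, then $\Pi(a)$ solves \eqref{eq:qde}. The map
$\Pi$ takes an $\sA$-basis of $\sH_t$ to a frame of $\cH$ over all of $\ft^*$.
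\end{proposition}

\begin{proof}
The $y$-derivative of the integral over $a_y$ is $e^{-y/\hbar}I_\eta$, where
$I_\eta=\int_{\partial a_y}\gamma^{h/\hbar}\eta/df$. We need two polynomial bounds on $I_\eta$.

First fix $t$. By Hardt's theorem \cite[9.3.2]{BCR}, $f$ is semialgebraically trivial over a
half-line. So the cycles $\partial a_y$ may be chosen to lift a semialgebraic family. Their
volumes, and the sizes of $\eta/df$ and of $\gamma^{\pm1}$ on them, are bounded by a power of
$y$. The arguments of the coordinates of $\gamma$ remain bounded, since the curves of a
semialgebraic family wind a bounded number of times. Thus $I_\eta$ grows at most polynomially
in $y$, locally uniformly in $h$. This gives convergence and holomorphy in $h$. It also shows
that the boundary terms in Stokes' formula tend to zero, so that the period factors through
$\mathrm{GM}$.

Next fix $h$, and let $t$ vary in a small polydisc. By Proposition~\ref{p:thimbles}, $I_\eta$
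is a finite sum $\sum y^\mu(\log y)^i\phi_{\mu,i}(t,y)$, with $\phi_{\mu,i}$ single-valued and
holomorphic for large $|y|$. By the regularity of the Gauss--Manin connection
\cite[II.7]{De1}, each $\phi_{\mu,i}(t,\cdot)$ is meromorphic at $y=\infty$. Its Laurent
coefficients are holomorphic in $t$, so Baire's theorem bounds the order of the pole
independently of $t$. Hence the growth of $I_\eta$ is also polynomial locally uniformly in
$t$. The $q_j$-derivative of the integral over $a_y$ differs from the integral of the
Gauss--Manin derivative by the boundary term $e^{-y/\hbar}I_{(\partial f/\partial q_j)\eta}$.
Letting $y\to\infty$ and using Theorem~\ref{t:chow}(1), we obtain \eqref{eq:qde}.

For the last assertion we use the comparison theorem for exponential periods. Integration is a
perfect pairing between the algebraic de Rham cohomology of a flat connection and its rapid
decay homology \cite{Hi}. For a regular connection twisted by $e^{-f/\hbar}$, the latter is
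the homology relative to $\{\re f\gg0\}$, with coefficients in the local system of the regular
connection; see \cite{Sa,HR}. In our case Proposition~\ref{p:thimbles} identifies this group
in degree $d$ with $\sH_t\otimes_\sA\C$, where $e^\lambda\mapsto e^{2\pi\ii\ip{h,\lambda}/\hbar}$.
As $X_t$ is affine, the de Rham group of degree $d$ is the fiber of $\mathrm{GM}$ at
$(\hbar,h,t)$. By Theorem~\ref{t:chow}(1), this is the fiber of $\cH$ at $h$.
\end{proof}

\subsection{The $A$-model}
Let
$\Omega:=\{h\in\ft^*\mid\ip{h,\alpha^\vee}\notin\Z\setminus\{0\}\text{ for all }\alpha\in R\}$.
It is a connected open set containing $0$.

\begin{lemma}\label{l:frame}
Let $\hbar=1$. Each $s(E)$ extends holomorphically to $h\in\Omega$, and $s$ takes an
$\sA$-basis of $\sK$ to a frame of $\cH$ over $\Omega$.
\end{lemma}

\begin{proof}
We treat the three factors of \eqref{eq:s} in turn.

The sections $\mathrm{Ch}(E)$ are entire. The structure sheaves and the cohomology classes of
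the Schubert varieties have triangular matrices of restrictions to the fixed points. The
diagonal entries are $\prod(1-e^{-\alpha^\vee})$ and $\prod\alpha^\vee$ respectively, where
$\alpha^\vee$ runs over the normal weights of the Schubert cell. So the determinant of
$\mathrm{Ch}$ in these bases is a product of factors $(1-e^{-2\pi\ii z})/z$ with
$z=\ip{h,\alpha^\vee}$. It has no zero on $\Omega$.

On the fiber at $h$ of $H^*_{T^\vee}(G^\vee/B^\vee)$, the Chern roots $\delta_i$ act with
eigenvalues of the form $\ip{h,\alpha^\vee}$. For $h\in\Omega$ the function $\Gamma(1+z)$ is
holomorphic and nonzero at these values. So the Gamma class is holomorphic and invertible on
$\Omega$.

By localization on the space of stable maps, $S_\beta$ is a rational function of $h$. On a
fixed component, $\mathfrak c$ is either nilpotent or a constant $\alpha^\vee/m$ with
$m\ge1$ an integer. So the poles of $S_\beta$ lie on the hyperplanes
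$\ip{h,\alpha^\vee}=-m$, or on hyperplanes through the origin coming from the normal bundles.
The latter do not occur, because $S_\beta$ is a power series in $h$. Thus $S_\beta$ is regular
on $\Omega$.

Write the operator $\sum_jc_1(L_j)\star$ as a finite sum
$D_0+\sum_{\beta'\ne0}q^{\beta'}D_{\beta'}$, and put $|\beta|=\sum_j\beta_j$. Equation
\eqref{eq:qde} gives
\[
|\beta|S_\beta+[D_0,S_\beta]=-\sum_{\beta'\ne0}D_{\beta'}S_{\beta-\beta'}.
\]
On a compact subset of $\Omega$ we deduce that
$\|S_\beta\|\le C|\beta|^{-1}\max_{\beta'}\|S_{\beta-\beta'}\|$ for large $|\beta|$, the
maximum being over the finitely many $\beta'$ that occur. Hence the series $S$ converges for
all $q$, locally uniformly on $\Omega$. It is a matrix solution of \eqref{eq:qde} that is
invertible for small $q$, so it is invertible for all $q$.
\end{proof}

\section{The integral mirror theorem}\label{s:main}

\begin{theorem}\label{t:main}
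Fix $t\in Z(L_P)$ and a logarithm of $t$. There is a unique isomorphism of $\sA$-modules
$\Cyc:\sK\to\sH_t$ such that $\Pi\circ\Cyc=s$ for all $\hbar>0$. It has the following
properties.
\begin{enumerate}
\item $[\Cyc E,\Cyc E')=\chi(E,E')$ for all $E,E'\in\sK$.
\item $\Cyc(\cO_Y)=C_+$ if the logarithm of $t$ is real.
\item Tensoring with $L_j^{-1}$ corresponds to the monodromy around $q_j=0$, and tensoring
with $\omega_Y$ corresponds to $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $\Pi$ is injective by Proposition~\ref{p:periods}. This gives uniqueness. It also
shows that (2) and (3) follow from the identity $\Pi\circ\Cyc=s$, in view of
Theorem~\ref{t:chow}(3), \S\ref{s:quantum} and Proposition~\ref{p:seifert}(2). Both sides of
the identity solve \eqref{eq:qde}, so it suffices to treat $t=1$ with logarithm $0$.

\smallskip\noindent\emph{Step 1: reduction to the adjoint torus.}
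Let $\Lambda_0\subset\Lambda$ be the coroot lattice of $G$, which is the root lattice of
$G^\vee$. Put $\sA_0=\Z[\Lambda_0]$, and let $\mathbb F$ be its fraction field. We have
$\sK=\sK_0\otimes_{\sA_0}\sA$, where $\sK_0$ is the equivariant $K$-group for the adjoint
torus of $G^\vee$. Note that $\omega_Y\in\sK_0$.

On $X_1$ the map $\gamma=\gamma_0$ lifts to $T_{\rm sc}$. So $\widetilde X_1$ is a disjoint
union of $\Lambda_0$-coverings, permuted simply transitively by $\Lambda/\Lambda_0$. Let
$\sH_0$ be the relative homology of the one that contains $C_+$. Then
$\sH_1=\sH_0\otimes_{\sA_0}\sA$, and $\sH_0$ is stable under $M$. Both $\sK_0$ and $\sH_0$ are
free of rank $|W^P|$ and unimodular over $\sA_0$. It is enough to compare them.

\smallskip\noindent\emph{Step 2: comparison at the generic point.}
Continue the identity of Theorem~\ref{t:chow}(3) along the loop $\nu(e^{\ii\theta})$. By
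\S\ref{s:quantum} and Proposition~\ref{p:seifert}(2), we get
\begin{equation}\label{eq:powers}
\Pi(M^mC_+)=s(\omega_Y^m)\qquad(m\in\Z,\ \hbar>0).
\end{equation}
The restrictions $e^{w\nu}$ of $\omega_Y$ to the fixed points are distinct. Let
$\Delta\in\sA_0$ be their Vandermonde determinant. By Cramer's rule,
\begin{equation}\label{eq:cramer}
\Delta\cdot\sK_0\subset\bigoplus_{0\le m<|W^P|}\sA_0\,\omega_Y^m .
\end{equation}
Define an $\mathbb F$-linear map $\Cyc:\sK_0\otimes\mathbb F\to\sH_0\otimes\mathbb F$ by
$\omega_Y^m\mapsto M^mC_+$ for $0\le m<|W^P|$. By \eqref{eq:powers}, we have $\Pi\circ\Cyc=s$
as meromorphic functions of $h$, for every $\hbar>0$. By \eqref{eq:powers} and the injectivity
of $\Pi$, the map $\Cyc$ intertwines multiplication by $\omega_Y$ with $M$. Let $\Theta$ be
its matrix in $\sA_0$-bases of $\sK_0$ and $\sH_0$.

\smallskip\noindent\emph{Step 3: absence of poles.}
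Take $\hbar=1$, and regard the entries of $\Theta$ as rational functions on the torus
$\Spec\C[\Lambda_0]$. The map $h\mapsto\exp(2\pi\ii h)$ is a covering of this torus by
$\ft^*$. By Proposition~\ref{p:periods} and Lemma~\ref{l:frame}, the pullback of $\Theta$ is
the transition matrix between two holomorphic frames over $\Omega$. So $\Theta$ is invertible,
and $\Theta^{\pm1}$ is regular on the image of $\Omega$.

This image contains the identity and the complement of the hypersurfaces $\ker\alpha^\vee$.
Each $\alpha^\vee$ is conjugate to a simple coroot, hence primitive in $\Lambda_0$. So each
$\ker\alpha^\vee$ is irreducible and passes through the identity, and it cannot be a polar
divisor. We conclude that $\Theta^{\pm1}$ has entries in
$\C[\Lambda_0]\cap\mathbb F=\Q[\Lambda_0]$.

\smallskip\noindent\emph{Step 4: integrality.}
By \eqref{eq:cramer}, the matrix $\Delta\Theta$ has entries in $\sA_0$. The element $\Delta$
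is a product of differences of distinct monomials, so it is nonzero modulo every prime. By
Step~3 and Gauss's lemma, $\Theta$ has entries in $\sA_0$. Thus $\Cyc(\sK_0)\subset\sH_0$.

\smallskip\noindent\emph{Step 5: the forms.}
By Step~3, the forms $[\Cyc E,\Cyc E')$ and $\chi(E,E')$ are both unimodular on the
$\Q[\Lambda_0]$-module $\sK_0\otimes\Q$. So there is an automorphism $c$ of this module with
\[
[\Cyc E,\Cyc E')=\chi(E,cE').
\]
By Proposition~\ref{p:seifert}(1), the first form also satisfies \eqref{eq:serre}. Applying
this relation twice shows that both forms are invariant under $\omega_Y$. Hence $c$ commutes
with $\omega_Y$, whose eigenvalues $e^{w\nu}$ are distinct. So $c$ is diagonal in the fixed
point basis. It is therefore multiplication by a unit of the ring $\sK_0\otimes\Q$, which we
again call $c$. Using \eqref{eq:serre} for each form, we find
\[
\chi(E,cE')=(-1)^d\,\overline{\chi(E',cE\otimes\omega_Y)}=\chi(cE,E')=\chi(E,c^\vee E'),
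\]
and so $c=c^\vee$.

Each restriction $c|_w$ is a unit of $\Q[\Lambda_0]$, that is, a rational multiple of a
monomial. It is fixed by the involution, so it is a constant. Evaluating at the identity of
the torus shows that this constant is the rank of $c$, which does not depend on $w$. Thus $c$
is a scalar. Since $[C_+,C_+)=1=\chi(\cO_Y,\cO_Y)$, we have $c=1$. This proves (1).

\smallskip\noindent\emph{Step 6: surjectivity.}
Both forms are unimodular over $\sA_0$. Taking Gram determinants in (1), we see that
$\det\Theta\cdot\overline{\det\Theta}$ is a unit of $\sA_0$. By Step~4, $\det\Theta$ lies in
$\sA_0$, so it is a unit. Hence $\Cyc(\sK_0)=\sH_0$.
\end{proof}

\subsection{Stokes data}
Set $h=0$. Tensoring Theorem~\ref{t:main} with $\Z$ over $\sA$, and using
Proposition~\ref{p:thimbles}, we obtain an isometry $K(Y)\cong H_d(X_t,f^{-1}(y);\Z)$. Let
$QH_t$ be the small quantum cohomology algebra at $t$. For $x\in\Spec QH_t$, let $u(x)$ be the
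value of $c_1(Y)$ at $x$.

\begin{corollary}\label{c:stokes}
Assume that distinct numbers $u(x)$ have distinct imaginary parts. There is a decomposition
$K(Y)=\bigoplus_xK_x$, in which the rank of $K_x$ is the length of $QH_t$ at $x$, with the
following properties.
\begin{enumerate}
\item $\chi(K_x,K_{x'})=0$ if $x\ne x'$ and $\im u(x)\le\im u(x')$.
\item For $E\in K_x$, the function $e^{u(x)/\hbar}s(E)$ grows at most polynomially as
$\hbar\to0$ in a sector $|\arg\hbar|<\pi/2+\varepsilon$.
\item If $x$ is a reduced point and $E$ generates $K_x$, then $\chi(E,E)=1$. In the same
sector, $\hbar^{-d/2}e^{u(x)/\hbar}s(E)$ tends to a nonzero multiple of the idempotent of $x$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{t:chow}(2), $\Spec QH_t$ is the critical scheme of $f_q$, and $u(x)=f_q(x)$.
Apply \eqref{eq:thimbles} to the half-lines $u(x)+\R_{\ge0}$, and let $K_x=\Cyc^{-1}(\sH_x)$.

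If $\im u(x)<\im u(x')$, the first half-line can be turned clockwise without meeting the
second. If $u(x)=u(x')$, then after the turn the two chains could meet only near the critical
fiber, where they lie in disjoint Milnor balls. This proves (1).

For $E\in K_x$, the pairing $(s(E),\sigma)$ is the Laplace transform of $I_{\eta_\sigma}$
along $u(x)+\R_{\ge0}$. This function has moderate growth at both ends, and $\eta_\sigma$ is
polynomial in $\hbar$. The half-line can be rotated by a small angle in either direction
without meeting a critical value. This proves (2).

In case (3), $\Cyc(E)$ is a thimble, so $\chi(E,E)=1$ by Proposition~\ref{p:seifert}(3). By
stationary phase and Theorem~\ref{t:chow}(2), the quantity
$\hbar^{-d/2}e^{u(x)/\hbar}(s(E),\sigma)$ tends to a fixed nonzero multiple of $\sigma(x)$. Up
to a nonzero scalar, $\sigma(x)$ is the pairing of $\sigma$ with the idempotent of $x$.
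\end{proof}

\subsection{Example: Bessel functions}
For $Y=\mathbb P^1$ and $\hbar=1$ we have $f=x+q/x$, $\omega=dx/x$ and
$\gamma^h=(x/\sqrt q)^a$, where $a=\ip{h,\alpha^\vee}$. With all Bessel functions evaluated at
$2\sqrt q$, the period of $\omega$ over $C_+=\R_{>0}$ is
$2K_a=\pi(I_{-a}-I_a)/\sin\pi a$. Monodromy around $q=0$ multiplies $I_{\pm a}$ by
$e^{\pm\pi\ii a}$. So the class $\cO-e^{\varpi^\vee}\cO(-1)$, which is the structure sheaf of
a fixed point, has period $2\pi\ii e^{\pi\ii a}I_a$. Its cycle is the Schl\"afli contour. At
$a=0$ this contour is homologous to the unit circle.

\section{Purity over finite fields}\label{s:finite}
Let $k$ be a finite field and $\ell$ a prime invertible in $k$. For a function $g$, write
$\AS(g)$ for the pullback by $g$ of the Artin--Schreier sheaf of $\mathbf e$. Let $\cK$ be the
Kummer sheaf of $\vartheta$ on $T$, and put $\cL=\AS(f)\otimes\gamma^*\cK$ on $X$.

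\begin{theorem}\label{t:pure}
The natural map $R\pi_!\cL\to R\pi_*\cL$ is an isomorphism. This complex is concentrated in
degree $d$, where it is a lisse $\overline\Q_\ell$-sheaf of rank $|W^P|$, pure of weight $d$.
\end{theorem}

Theorem~\ref{intro:pure} follows by the trace formula. For the geometric assertions we work
over $\bar k$.

\subsection{Vanishing at the boundary}
Let $S$ be a noetherian $\bar k$-scheme with maps $q:S\to\A^J$ and $a:S\to\A^1$. Let
$g:S'\to S$ be a morphism of noetherian schemes such that $a$ is invertible on $S'$. On
$N^\circ\times S'$ consider
\[
\cL'=\AS(f_q/a)\otimes\gamma_0^*\cK\otimes\mathcal M,
\]
where $\mathcal M$ is a lisse sheaf pulled back from $S'$. Let $j:N^\circ\to N$ be the
inclusion. We argue with finite coefficients and then pass to $\overline\Q_\ell$. In the
applications $g$ is the identity or the geometric generic point of a trait, so the complexes
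to which this passage is applied are constructible.

\begin{lemma}\label{l:clean}
The complex $\cG=R(j\times g)_*\cL'$ has zero stalk at a geometric point $(u,s)$ of
$N\times S$ in each of the following cases:
\begin{enumerate}
\item $a(s)=0$ and $\kappa(u,q(s))\ne0$;
\item $a(s)\ne0$, $q(s)\in\G_m^J$ and $u\notin N^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $N_-$ with $\fn_-$ as a variety, through a product of root subgroups. Then $\cZ$ is
an open subset of $N\times\fn_-$. Define
\[
\cZ_S=\{(u,\xi,s)\in N\times\fn_-\times S\mid(u,a(s)\xi)\in\cZ\}.
\]
The maps $u$ and $u'$ give two morphisms $p_1,p_2:\cZ_S\to N\times S$ of smooth $S$-schemes.
Over a point with $a(s)\ne0$ they are the two smooth maps of \S\ref{s:corr}. Over a point with
$a(s)=0$ both are the projection $N\times\fn_-\to N$. So $p_1$ and $p_2$ are smooth.

The function $\varphi_q$ vanishes at $\xi=0$. Therefore, in the universal case
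$S=\A^J\times\A^1$, the quotient $\varphi_q(u,a\xi)/a$ is regular, and we pull it back to a
function $\tilde\varphi$ on $\cZ_S$. By Lemma~\ref{l:corr}(2), it equals $\kappa(u,q)(\xi)$
where $a=0$. Let $\mathcal N=\AS(\tilde\varphi)\otimes\bar b^*\cK$, a lisse sheaf of rank one
on $\cZ_S$. By Lemma~\ref{l:corr}(1), the two pullbacks of $N^\circ\times S'$ to $\cZ_S$
coincide, and on them $p_2^*\cL'\cong p_1^*\cL'\otimes\mathcal N$. Smooth base change and the
projection formula give
\begin{equation}\label{eq:equivariant}
p_2^*\cG\cong p_1^*\cG\otimes\mathcal N .
\end{equation}

In both cases there is a map $\A^1\to\cZ_S$ that is contracted to $(u,s)$ by $p_1$ and by
$p_2$, and along which $\mathcal N$ becomes $\AS(cz)$ with $c\ne0$. In case (1) take
$z\mapsto(u,z\xi,s)$, where $\kappa(u,q(s))(\xi)\ne0$. In case (2) take the curve
$(u,m(z),u)$ in $\cZ$ given by Proposition~\ref{p:kappa}(2). Pull \eqref{eq:equivariant} back
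to this line and take cohomology. The left side gives $\cG_{(u,s)}$. The right side gives
zero, since $H^*(\A^1,\AS(cz))=0$.
\end{proof}

Let $\overline N$ be the weighted projective space with coordinates $z_\alpha$ and one more
coordinate $\tau$, of weight one. It contains $N$ as the locus $\tau\ne0$. Let
$\bar j:N^\circ\to\overline N$ be the inclusion.

\begin{lemma}\label{l:infinity}
With $\overline\Q_\ell$-coefficients, $R(\bar j\times g)_*\cL'$ vanishes on
$(\overline N\setminus N)\times S$.
\end{lemma}

\begin{proof}
We first work on the cone $N\times\A^1$. A point $(u,\tau)$ with $\tau\ne0$ maps to
$\tau^{-1}\cdot u\in N$. By \eqref{eq:homog} and \eqref{eq:f},
\[
f_q(\tau^{-1}\cdot u)/a=f_{\tau\cdot q}(u)/(\tau a),
\]
and $\gamma_0(\tau^{-1}\cdot u)$ differs from $\gamma_0(u)$ by a cocharacter evaluated at
$\tau$. So the pullback of $\cL'$ is a sheaf of the same type, for the morphism
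$S'\times\G_m\to S\times\A^1$ and the functions $\tau\cdot q$ and $\tau a$. Both functions
vanish at $\tau=0$. By Proposition~\ref{p:kappa}(1) and Lemma~\ref{l:clean}(1), the direct
image on the cone vanishes at all points with $\tau=0$ and $u\ne1$.

To descend, fix $\alpha\in R_N$, put $m=\hgt\alpha$, and let $\Sigma=\{z_\alpha=1\}$ in the
cone. The action map $\G_m\times\Sigma\to\{z_\alpha\ne0\}$ is a $\mu_m$-torsor, hence a
composite of a universal homeomorphism and an \'etale map. Direct images commute with base
change along this map and along the projection $\G_m\times\Sigma\to\Sigma$. So the direct
image on $\Sigma\times S$ vanishes where $\tau=0$.

Finally, $\Sigma$ is finite over the chart $\{z_\alpha\ne0\}=\Sigma/\mu_m$ of $\overline N$,
and it is a $\mu_m$-torsor where $\tau\ne0$. The trace map shows that the stalks in question,
with finite coefficients, are annihilated by $m$. They therefore vanish with
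$\overline\Q_\ell$-coefficients. These charts cover $\overline N\setminus N$.
\end{proof}

\subsection{Proof of Theorem \ref{t:pure}}
Take $a=1$ and $S'=S=Z(L_P)$. Lemmas \ref{l:clean}(2) and \ref{l:infinity} show that the
extension of $\cL$ by zero to $\overline N\times Z(L_P)$ equals its derived direct image. As
$\overline N$ is proper, $R\pi_!\cL\cong R\pi_*\cL$.

The same argument over a geometric point gives $H^*_c(X_t,\cL)\cong H^*(X_t,\cL)$. Since $X_t$
is smooth and affine, these groups vanish outside degree $d$. By \cite[3.3]{De2}, the first
has weights $\le d$ in that degree and the second has weights $\ge d$. This proves purity.

Next let $S$ be a strictly henselian trait over $Z(L_P)$, let $S'$ be its geometric generic
point, and keep $a=1$. The nearby cycles of $\bar j_!\cL=R\bar j_*\cL$ vanish on
$\overline N\setminus N^\circ$ by the two lemmas. On $N^\circ$ they equal $\cL$, by
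smoothness. By proper base change, every specialization map of $R^d\pi_!\cL$ is bijective. So
this sheaf is lisse.

It remains to find its rank. Fix $q\in\G_m^J(\bar k)$. Let $S$ be the strict henselization of
the $a$-line at $0$, and $S'$ its geometric generic point. By \eqref{eq:homog}, the cohomology
of $\AS(f_q/a)\otimes\gamma_0^*\cK$ on $N^\circ\times S'$ is the stalk of $R\pi_!\cL$ at
$a^{-1}\cdot q$. It is also the cohomology of the nearby cycles on $\overline N$. By Lemmas
\ref{l:clean}(1) and \ref{l:infinity}, these are supported on the zeros of $\kappa(\cdot,q)$,
which are the critical points of $f_q$.

Let $x$ be such a point, and let $V_x$ be the space of vanishing cycles of $f_q$ at $x$, in
degree $d-1$. The Kummer sheaf is \'etale locally trivial, and subtracting $f_q(x)$ from $f_q$
only twists by a rank one sheaf on $S'$. So \cite[Lem.~2.1]{Fu} applies. It says that the
stalk of the nearby cycles at $x$ is concentrated in degree $d$, where it is the local Fourier
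transform $\mathcal F^{(0,\infty')}(V_x)$. By \cite[2.4.3]{La}, this space has dimension
$\dim V_x+\mathrm{Swan}(V_x)$. By Deligne's formula \cite[XVI, 2.4]{SGA7}, that number is the
length of the critical scheme of $f_q$ at $x$. These lengths add up to $|W^P|$, by
Proposition~\ref{p:kappa}(3). \qed

\begin{thebibliography}{HLYZZ}
\bibitem[AGV]{AGV} V. Arnold, S. Gusein-Zade, A. Varchenko, \emph{Singularities of
differentiable maps, II}, Birkh\"auser, 1988.
\bibitem[BBM]{BBM} R. Bezrukavnikov, A. Braverman, I. Mirkovi\'c, \emph{Some results about
geometric Whittaker model}, Adv. Math. 186 (2004).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer,
1998.
\bibitem[BK]{BK} A. Berenstein, D. Kazhdan, \emph{Geometric and unipotent crystals II},
Contemp. Math. 433 (2007).
\bibitem[Br]{Br} S. A. Broughton, \emph{Milnor numbers and the topology of polynomial
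hypersurfaces}, Invent. Math. 92 (1988).
\bibitem[CGZ]{CGZ} R. Cass, M. P. Gu, E. Zelingher, \emph{Kloosterman sheaves and Bessel
functions for generic principal series of finite groups}, arXiv:2608.24836.
\bibitem[Ch1]{Ch1} C. H. Chow, \emph{The $D_\hbar$-module mirror conjecture for flag
varieties}, arXiv:2311.15523.
\bibitem[Ch2]{Ch2} C. H. Chow, \emph{Gamma conjecture I for flag varieties},
arXiv:2501.13221.
\bibitem[Co]{Co} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.
\bibitem[De1]{De1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers
r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[De2]{De2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Fu]{Fu} L. Fu, \emph{A Thom--Sebastiani theorem in characteristic $p$}, Math. Res.
Lett. 21 (2014); arXiv:1105.5210.
\bibitem[GGI]{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum
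cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem[Hi]{Hi} M. Hien, \emph{Periods for flat algebraic connections}, Invent. Math. 178
(2009).
\bibitem[HK]{HK} X. Hu, H.-Z. Ke, \emph{Gamma conjecture II for quadrics}, Math. Ann. 387
(2023).
\bibitem[HKLS]{HKLS} J. Hu, H.-Z. Ke, C. Li, J. Song, \emph{Gamma conjectures for Milnor
hypersurfaces}, arXiv:2610.31150.
\bibitem[HLYZZ]{HLYZZ} T. Hinault, C. Li, T. Y. Yu, C. Zhang, S. Zhang, \emph{Unfolding of
equivariant F-bundles and application to the mirror symmetry of flag varieties}, preprint,
2025.
\bibitem[HNY]{HNY} J. Heinloth, B.-C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive
groups}, Ann. of Math. 177 (2013).
\bibitem[HR]{HR} M. Hien, C. Roucairol, \emph{Integral representations for solutions of
exponential Gau\ss--Manin systems}, Bull. Soc. Math. France 136 (2008).
\bibitem[Ir]{Ir} H. Iritani, \emph{An integral structure in quantum cohomology and mirror
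symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem[KK]{KK} B. Kostant, S. Kumar, \emph{$T$-equivariant $K$-theory of generalized flag
varieties}, J. Differential Geom. 32 (1990).
\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of
mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem[LLYZ]{LLYZ} C. Li, Z. Liu, T. Y. Yu, C. Zhang, \emph{Convergence and semisimplicity
of big quantum cohomology of flag varieties}, arXiv:2610.28418.
\bibitem[LT]{LT} T. Lam, N. Templier, \emph{The mirror conjecture for minuscule flag
varieties}, Duke Math. J. 173 (2024).
\bibitem[Ma]{Ma} I. G. Macdonald, \emph{The Poincar\'e series of a Coxeter group}, Math. Ann.
199 (1972).
\bibitem[Ri]{Ri} K. Rietsch, \emph{A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$},
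Adv. Math. 217 (2008).
\bibitem[Sa]{Sa} C. Sabbah, \emph{On the comparison theorem for elementary irregular
$D$-modules}, Nagoya Math. J. 141 (1996).
\bibitem[SGA7]{SGA7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie
alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.
\end{thebibliography}
\end{document}
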